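# Which linear relations have a topological Tverberg theorem?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simon gave sufficient conditions for every continuous map of a simplex to have points in pairwise disjoint faces whose images have equal averages or prescribed vanishing Fourier coefficients. We give a necessary and sufficient condition, valid for every real or complex homogeneous linear system, for such a theorem to hold at the expected simplex dimension for all target dimensions $d$. When the condition fails, the required simplex dimension exceeds the expected one by at least a constant times $d$, for all large $d$. For the classical Tverberg problem with $q$ parts, $q$ not a prime power, we raise the best known lower bound from $(q-1+\frac1{q+1}-o(1))d$ to $(q-o(1))d$. This is asymptotically exact whenever $q+1$ is a prime power.

## 1. Introduction

### 1.1 The problem

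Let $\mathbb K$ be $\mathbb R$ or $\mathbb C$, and put $\beta=\dim_{\mathbb R}\mathbb K$. The *support* of a point $x\in\Delta^n$ is the smallest face containing it, and $\dim x$ denotes the dimension of that face. A tuple of points is *disjoint* if their supports are pairwise disjoint. All maps are continuous.

A *system* is a linear subspace $U\subseteq\mathbb K^Q$, where $Q$ is a finite nonempty set. Write $q=|Q|$ and $m=\dim_{\mathbb K}U$. Given $f:\Delta^n\to\mathbb K^d$, a tuple $(x_i)_{i\in Q}$ *satisfies* $U$ if
$$\sum_{i\in Q}u_i f(x_i)=0\qquad\text{for all }u\in U.$$
A *solution* is a disjoint tuple satisfying $U$. Let $N(U,d)\le\infty$ be the least $n$ for which every $f:\Delta^n\to\mathbb K^d$ has a solution. For $q\ge2$, using $\partial\Delta^n$ instead makes no difference. Counting parameters gives the expected value
$$N_0(U,d)=\beta dm+q-1.$$
For the real Tverberg system $f(x_1)=\dots=f(x_q)$ we write $N_q(d)$. Its expected value is $(q-1)(d+1)$.

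### 1.2 Previous results

**Fourier systems.** Let $Q=G$ be a finite abelian group, and let $U$ express the vanishing of prescribed Fourier coefficients of $g\mapsto f(x_g)$. Simon [S, Theorem 3.2] proved that $N=N_0$ if a certain polynomial, a characteristic class for the translation action of $G$, is nonzero. His average-value Theorems 2.1 and 2.2 follow from this.

Leiner and Simon [LS] removed the polynomial condition for affine maps, and gave further continuous results for elementary abelian groups. Simon and Timofeyev [ST] treated orbit configurations for arbitrary finite groups. The optimality of the polynomial condition discussed in [S, §4.3] concerns abstract equivariant maps. It does not produce a map $f$ without solutions.

**The Tverberg system.** If $q$ is a prime power, then $N_q(d)=(q-1)(d+1)$ [BSS, Ö, V]. For other $q$ this fails for large $d$, by work of Özaydin, Mabillard–Wagner, Gromov, Frick and Blagojević–Frick–Ziegler [Ö, MW, G, F, BFZ2]. It fails for all $d\ge2q+1$ by [AMSW]. The best lower bound I know for large $d$ is due to Avvakumov, Karasev and Skopenkov [AKS]:
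$$N_q(d)\ge(d+1)q-q\Big\lceil\frac{d+2}{q+1}\Big\rceil-1=\Big(q-1+\frac1{q+1}\Big)d+O_q(1).$$
Blagojević, Frick and Ziegler conjectured that $N_q(d)=q(d+1)-1$ for such $q$ and $d>q$ [BFZ2, Conjecture 5.5]. Counterexamples with prescribed face dimensions appear in [BFS]. These counterexamples all rest on multiple Whitney tricks, which concern intersections and require codimension hypotheses.

### 1.3 New results

For $T\subseteq Q$, let $U_T$ be the space of vectors in $U$ supported in $T$. We have $U=U_T\oplus U_{Q\setminus T}$ exactly when multiplication by the indicator $1_T$ preserves $U$. Such sets $T$ therefore form a Boolean algebra. For its atoms $Q_j$, the systems $U_{Q_j}\subseteq\mathbb K^{Q_j}$ are the *components* of $U$. A system with one component is *connected*.

Let $\Gamma(U)$ be the group of permutations of $Q$ that preserve $U$.

**Definition.** A connected system $U$ is *good* if some elementary abelian subgroup $E\cong(\mathbb Z/p)^k$ of $\Gamma(U)$, with $p$ prime and $k\ge0$, fixes no nonzero vector of $U$. An arbitrary system is good if all its components are good. The prime may depend on the component.

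**Theorem A.** *Let $U$ be any system.*

1. *If $U$ is good, then $N(U,d)=N_0(U,d)$ for every $d\ge1$.*
2. *If $U$ is not good, there are $\varepsilon>0$ and $d_0$ such that $N(U,d)\ge N_0(U,d)+\varepsilon d$ for every $d\ge d_0$.*

Part 1 follows from the standard equivariant method. Part 2 is the main new result. For a system that is not good, the theorem leaves finitely many $d$ undecided, and I do not estimate $d_0$.

Simon's polynomial does not determine the answer. Take $G=\mathbb Z/4$, $\mathbb K=\mathbb C$ and a faithful character $\chi$. For each of the sets $\{\chi^2\}$ and $\{\chi^2,\chi^3\}$, the polynomial is nonzero exactly when $d=1$. The first system is good, since the involution $(0\,1)(2\,3)$ negates it. The second is not, by item 4 below.

**Corollary B.** *In item 4 take $\mathbb K=\mathbb C$, and in the other items take $\mathbb K=\mathbb R$.*

1. **Equal averages.** *Let $s\ge2$ and $Q=[s]\times[r]\times[t]$. Require that $f(x_{ijk})=y_{ij}$ be independent of $k$, and that $\frac1r\sum_jy_{ij}$ be independent of $i$. Then $N_0=(d+1)(q-1)-ds(r-1)$. The system is good if and only if $st$ is a prime power.*

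2. **Additive arrays.** *Let $Q=[s_1]\times\dots\times[s_k]\times[t]$. Require that $f(x_{i_1,\dots,i_k,l})=y_1(i_1)+\dots+y_k(i_k)$ for some functions $y_j$. Then $N_0=(d+1)(q-1)-d\sum_j(s_j-1)$. The system is good if and only if some $q/s_j$ is $1$ or a prime power.*

3. **Antipodal averages.** *In [S, Theorem 2.1] take $p=2$, $r\ge2$ and $h=k-a\ge1$. The dimension given there is $(d+1)(q-1)-d(h+r-1)$. For every $d$, the least dimension at which the same conclusion holds is*
$$(d+1)(q-1)-d\cdot\begin{cases}2^h,&r=2,\\ 2^{h-1}+r-1,&r\ge3.\end{cases}$$

4. **Regular polygons.** *Let $q\ge3$ and $\zeta=e^{2\pi i/q}$. Require that $f(x_j)=a+\zeta^jb$ for $j\in\mathbb Z/q$, with some $a,b\in\mathbb C^d$. The system is good if and only if $q$ is prime.*

5. **One equation.** *The equation $\sum_i a_if(x_i)=0$, with all $a_i\ne0$, is good if and only if the multiset $\{a_i\}$ is invariant under negation.*

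Item 1 shows that the prime-power hypothesis of [S, Theorem 2.2] is necessary for every number $r$ of averaged points. (The dimension printed there is $N_0+d$, although the proof gives $N_0$.) Item 2 determines the full range of the additivity statement from which [S, Theorem 2.1] is deduced. Item 4 shows that the Fourier statement behind the affine theorem [LS, Theorem 4.1(b)] fails for continuous maps in high dimensions, even for $q=4,8,9,\dots$.

For the Tverberg system we obtain an explicit constant.

**Theorem C.** *If $q\ge2$ is not a prime power, then $\liminf_{d\to\infty}N_q(d)/d\ge q$. If in addition $q+1$ is a prime power, as for $q=6,10,12,15,18,\dots$, then*
$$\lim_{d\to\infty}\frac{N_q(d)}d=q.$$

This proves the lower-bound half of the Blagojević–Frick–Ziegler conjecture asymptotically. For $q=6$, the previous asymptotic bounds were $36/7$ and $6$.

**Method.** No Whitney trick is used. We take a generic map into a slightly smaller space, determine how its solutions can overlap, and prescribe the remaining coordinates on those solutions. Lifting generic maps by means of equivariant maps is a familiar idea for double points; see [M]. The count in Lemma 5 is modelled on Hrushovski's predimension [H].

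## 2. Two tools

We use standard facts about semialgebraic sets [BCR]. A negative dimension bound means that the set is empty. A compact semialgebraic set on which a finite group acts freely by permuting coordinates is a finite free simplicial complex: triangulate the semialgebraic quotient and lift.

**Lemma 1.** *Let $V\subseteq\mathbb K^A$ be a system, and let $Y\subseteq(\Delta^n)^A$ be a semialgebraic set of tuples with pairwise distinct entries. Let $\mathcal P$ be the space of polynomial maps $\Delta^n\to\mathbb K^D$ of degree at most $\ell$, where $\ell\ge|A|$. For almost every $f\in\mathcal P$, the tuples in $Y$ satisfying $V$ form a semialgebraic set of dimension at most $\dim Y-\beta D\dim V$.*

*Proof.* For each $y\in Y$, evaluation $\mathcal P\to(\mathbb K^D)^A$ is onto, by interpolation. The maps under which $y$ satisfies $V$ thus form a subspace of real codimension $\beta D\dim V$. Hence the semialgebraic set of all such pairs $(y,f)$ has dimension $\dim Y+\dim\mathcal P-\beta D\dim V$. By Hardt's triviality theorem, its projection to $\mathcal P$ is a product over each piece of a finite semialgebraic partition. The bound holds over every piece of full dimension. ∎

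Given a finite list of systems, call a polynomial map $f:\Delta^n\to\mathbb K^D$ *generic* if this dimension bound holds for each listed $V$, whenever $Y$ is the set of tuples with distinct entries in a product of open faces. Generic maps are uniformly dense, by Lemma 1 and the Weierstrass theorem. Under a generic map, any tuple of distinct points satisfying a listed system $V$ has
$$\sum_a\dim y_a\ge\beta D\dim V.\tag{1}$$
The supports in (1) need not be disjoint. We also use repeatedly that having no solution in a given compact set of disjoint tuples is an open condition on $f$.

**Lemma 2.** *Let $W$ be a real representation of a finite group $\Gamma$, of dimension $w\ge1$. Suppose that every elementary abelian subgroup fixes a nonzero vector. Then there is an integer $b\ge1$ with the following property. Every finite free $\Gamma$-complex of dimension at most $z$, where $z\ge0$ is real, maps equivariantly to $W^c\setminus\{0\}$ for some*
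$$c\le\frac{bz}{bw+1}+b.$$

*Proof.* The representation $W\oplus W$ is oriented. Its Euler class $\xi\in H^{2w}(\Gamma;\mathbb Z)$ restricts to zero on every elementary abelian subgroup.

Quillen's theorem [QV] states that a class in $H^*(\Gamma;\mathbb F_p)$ which restricts to zero on all elementary abelian $p$-subgroups is nilpotent. Thus, for each prime $p$, some power of $\xi$ is divisible by $p$. Multiplying such powers, we find that some power of $\xi$ is divisible by $|\Gamma|$, and is therefore zero. So the Euler class of $W^b$ vanishes for some even $b\ge 2$.

The join $\Gamma^{*(bw+1)}$ is a free complex of dimension $bw$. In this dimension the Euler class is the only obstruction to a nowhere-zero section. Hence there is an equivariant map from $\Gamma^{*(bw+1)}$ to the sphere $S(W^b)$. Its $\ell$-fold join is an equivariant map
$$\Gamma^{*\ell(bw+1)}\to S(W^{b\ell}).$$
The source is $(\ell(bw+1)-2)$-connected, so it receives an equivariant map from every free complex of dimension less than $\ell(bw+1)$. Take $\ell=\lfloor z/(bw+1)\rfloor+1$ and $c=b\ell$. ∎

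## 3. Good systems

Inequality (1) shows that a solution for a generic map into $\mathbb K^d$ uses at least $\beta dm+q$ vertices. Thus $N\ge N_0$ always. Equality is trivial when $m=0$.

**Proposition 3.** *Let $m\ge1$ and $\Gamma\le\Gamma(U)$. If the Euler class of the $\Gamma$-representation $\operatorname{Hom}_{\mathbb K}(U,\mathbb K^d)$, with orientation coefficients, is nonzero, then $N(U,d)=N_0(U,d)$.*

This is Simon's argument with an arbitrary group of symmetries in place of the translations.

*Proof.* Put $k=\beta dm$ and $n=N_0$. The space $X$ of disjoint $q$-tuples in $\Delta^n$ is a free $\Gamma$-complex, and it is $(n-q)=(k-1)$-connected [BSS, Lemma 1]. Consequently $H^k(\Gamma)\to H^k(X/\Gamma)$ is injective for all coefficients. If $f$ had no solution, then $x\mapsto\big(u\mapsto\sum_iu_if(x_i)\big)$ would be a nowhere-zero equivariant map. The Euler class would then vanish. ∎

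*Proof of Theorem A(1).* Suppose that $m\geq1$ and an elementary abelian $p$-group $E\le\Gamma(U)$ has $U^E=0$. Then $\operatorname{Hom}_{\mathbb K}(U,\mathbb K^d)$ is a sum of nontrivial irreducible real representations of $E$. Its mod $p$ Euler class is a product of nonzero linear forms in a polynomial subring of $H^*(E;\mathbb F_p)$, so it is nonzero. Proposition 3 gives $N=N_0$. This step does not require $U$ to be connected.

For a good system with components $U_j$, we have $N_0(U,d)+1=\sum_j(N_0(U_j,d)+1)$. Partition the vertices accordingly, and solve each component in its own face. ∎

## 4. Systems that are not good

**Proposition 4.** *Let $U$ be connected and not good. There are $\varepsilon>0$ and $d_0$ such that, for all $d\ge d_0$ and all $n$, some map $\Delta^n\to\mathbb K^d$ has no solution with $\sum_i\dim x_i\le\beta d(m+\varepsilon)$.*

*Proof of Theorem A(2) from Proposition 4.* Apply the proposition to a component that is not good, with $n=N_0(U,d)+\lfloor\beta\varepsilon d\rfloor$. The excluded tuples form a compact set, so we may take the map to be generic for the other components. By (1), a solution of $U$ would use more than $\beta d(m+\varepsilon)+q\ge n+1$ vertices. Hence there is none, and $N(U,d)\ge n+1\geq N_0(U,d)+\varepsilon d$. ∎

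The rest of this section proves Proposition 4. Since $U$ is not good, $m\ge1$. Put $\Gamma=\Gamma(U)$ and $w=\beta m$. Let $b$ be given by Lemma 2 for $W=U$, and set
$$\alpha=\frac1{4(bw+1)}.$$

### 4.1 A polytope of support dimensions

Put $\nu(T)=\dim U_T$. Since $U_S\cap U_T=U_{S\cap T}$ and $U_S+U_T\subseteq U_{S\cup T}$,
$$\nu(S)+\nu(T)\le\nu(S\cap T)+\nu(S\cup T).\tag{2}$$
For $\kappa\in\mathbb R^Q$ write $\kappa(T)=\sum_{i\in T}\kappa_i$. Consider the $\Gamma$-invariant polytope
$$P=\{\kappa:\ \kappa(T)\ge\nu(T)\text{ for all }T\subseteq Q,\quad\kappa(Q)=m\}.$$

For $C\subseteq P$ and $\rho>0$, let $X_d(C,\rho)$ be the set of disjoint tuples $x\in(\Delta^n)^Q$ for which some $\kappa\in C$ satisfies
$$\dim x_i\le\beta d(\kappa_i+\rho)\qquad\text{for all }i.$$
It is a finite union of products of closed faces, hence compact and semialgebraic.

Call $C$ *avoidable* if there is $\rho\in(0,1)$ such that, for all sufficiently large $d$ and all $n$, some map $\Delta^n\to\mathbb K^{d'}$ with $d'\le(1-\rho)d$ has no solution in $X_d(C,\rho)$.

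**It suffices to show that $P$ is avoidable.** Suppose it is, with constant $\rho$. The compact sets
$$P_\varepsilon=\{\kappa:\ \kappa(T)\ge\nu(T)\text{ for all }T,\quad\kappa(Q)\le m+\varepsilon\}$$
decrease to $P$ as $\varepsilon\to0$. Choose $\varepsilon>0$ so that every point of $P_\varepsilon$ is within $\ell^\infty$-distance $\rho$ of $P$.

Pad the avoiding map with zeros to obtain a map into $\mathbb K^d$. Perturb it to be generic for all $U_T$, still with no solution in $X_d(P,\rho)$. If a solution had $\sum_i\dim x_i\le\beta d(m+\varepsilon)$, then (1) would put $(\dim x_i/(\beta d))_i$ in $P_\varepsilon$. The solution would then lie in $X_d(P,\rho)$, a contradiction.

### 4.2 The inductive step

List the nonempty faces of $P$ in order of nondecreasing dimension. Let $\Phi$ be one of them, and let $B$ be the union of the preceding faces. Assume that $B$ is avoidable with constant $\rho_0$; this is trivial if $B$ is empty. We show that $B\cup\Phi$ is avoidable.

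Let
$$C=\{\kappa\in\Phi:\operatorname{dist}_\infty(\kappa,B)\ge\rho_0/2\},$$
where the distance to the empty set is infinite. This is a compact subset of the relative interior of $\Phi$.

Call $T\subseteq Q$ *tight* if $\kappa(T)=\nu(T)$ throughout $\Phi$. The sets $\emptyset$ and $Q$ are tight. By (2), unions and intersections of tight sets are tight. By compactness, there is $\gamma\in(0,1]$ such that
$$\kappa(T)-\nu(T)\ge\gamma\qquad\text{for all }\kappa\in C\text{ and all non-tight }T.$$

Choose $\tau>0$ with $2\tau\le\rho_0$ and $8(m+1)\tau\le\gamma$. Put $\rho=\alpha\tau/q$. Since $\rho\le\rho_0/2$,
$$X_d(B\cup\Phi,\rho)\subseteq X_d(B,\rho_0)\cup X_d(C,\rho).\tag{3}$$
For large $d$, put
$$e=\lceil\tau d\rceil,\qquad D=d-e,\qquad\mu=\beta e(m+1).$$
Then $e\le2\tau d$, and so
$$D\ge(1-\rho_0)d,\qquad q\rho d\le\alpha e,\qquad\beta\gamma d\ge4\mu,\qquad\beta D\ge3\mu.\tag{4}$$

By the induction hypothesis, padding and perturbation, there is a map $f:\Delta^n\to\mathbb K^D$ that has no solution in $X_d(B,\rho_0)$ and is generic for the following finite list:

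* the systems $U_T\subseteq\mathbb K^T$;
* the systems obtained by gluing two copies of $Q$ along a bijection between two subsets, and taking the sum of the two copies of $U$.

Let $Z$ be the set of solutions for $f$ in $X_d(C,\rho)$. It is compact and semialgebraic. We will prove the following.

**Claim.** *There is a map $g:\Delta^n\to\mathbb K^c$, with $c\le(1-2\alpha)e+b$, that has no solution in $Z$.*

The claim completes the inductive step. By (3), the map $(f,g)$ has no solution in $X_d(B\cup\Phi,\rho)$. Once $\alpha e\ge b$, its target dimension satisfies
$$D+c\le d-\alpha e\le(1-\rho)d.$$
None of the lower bounds imposed on $d$ depends on $n$.

### 4.3 How solutions overlap

For $x\in Z$ and $T\subseteq Q$, define
$$\delta_x(T)=\sum_{i\in T}\dim x_i-\beta D\nu(T).$$
This is nonnegative by (1). Let $\kappa\in C$ witness that $x\in X_d(C,\rho)$. If $T$ is tight, then
$$\delta_x(T)\le\beta d(\nu(T)+q\rho)-\beta D\nu(T)\le\beta e(\nu(T)+\alpha)\le\mu.\tag{5}$$
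For any $T$, the inequality $\delta_x(Q)\ge0$ gives
$$\sum_{i\in T}\dim x_i\ge\beta Dm-\beta d\big(\kappa(Q\setminus T)+q\rho\big)\ge\beta d\,\kappa(T)-\mu.$$
Hence, if $T$ is not tight,
$$\delta_x(T)\ge\beta\gamma d-\mu\ge3\mu.\tag{6}$$

For a nonempty tight set $T$, let $Z_T$ be the projection of $Z$ to $(\Delta^n)^T$. Its tuples satisfy $U_T$. Applying genericity in each product of open faces that meets $Z_T$, and using (5), we obtain
$$\dim Z_T\le\beta e(\nu(T)+\alpha).\tag{7}$$

**Lemma 5.** *Let $x,y\in Z$. Let $I$ and $J$ index their common points in $x$ and $y$ respectively, and define the bijection $\pi:I\to J$ by $x_i=y_{\pi(i)}$. Then $I$ and $J$ are tight, and $\pi$ carries $U_I$ onto $U_J$. A set $T\subseteq I$ is tight if and only if $\pi(T)$ is tight.*

*Proof.* Let $A$ be the set of all points occurring in $x$ or $y$. Transport $U$ to $\mathbb K^A$ along each of the injections $x,y:Q\to A$, extending by zero. Call the resulting subspaces $U^x$ and $U^y$, and put $k=\dim(U^x\cap U^y)$. The intersection is contained in the copy of $U_I$ and in the copy of $U_J$. In particular, $k\le\nu(I)$.

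The distinct points of $A$ satisfy the listed system $U^x+U^y$, which has dimension $2m-k$. By (1),
$$0\le\sum_{a\in A}\dim a-\beta D(2m-k)=\delta_x(Q)+\delta_y(Q)-\delta_x(I)-\beta D(\nu(I)-k).$$
Together with (5), this gives
$$\delta_x(I)+\beta D(\nu(I)-k)\le2\mu.$$
Both terms on the left are nonnegative. By (6), $I$ is tight, and by (4), $k=\nu(I)$. Symmetrically, $J$ is tight and $k=\nu(J)$.

The copies of $U_I$ and $U_J$ therefore both equal $U^x\cap U^y$. Thus $\pi$ carries $U_I$ onto $U_J$. For $T\subseteq I$ it follows that $\nu(T)=\nu(\pi(T))$, and hence $\delta_x(T)=\delta_y(\pi(T))$. The last assertion now follows from (5) and (6). ∎

### 4.4 Proof of the claim when only $\emptyset$ and $Q$ are tight

In this case $\Phi=P$, and $B$ is the union of its proper faces. So $C$ and $Z$ are $\Gamma$-invariant, and the action on $Z$ is free. By (7) and Lemma 2, there is an equivariant map
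$$\phi:Z\to U^c\setminus\{0\},\qquad c\le\frac{b\beta(m+\alpha)}{bw+1}\,e+b\le(1-3\alpha)e+b.$$
Here we used $b\beta\alpha\le1/4$. Regard $\phi(x)$ as a tuple $(\phi_i(x))_{i\in Q}$ of vectors in $\mathbb K^c$.

On the set of all points occurring in tuples of $Z$, define
$$g(x_i)=\overline{\phi_i(x)}.$$
This is well defined. Indeed, if $x_i=y_j$, then Lemma 5 gives $I=J=Q$ and $\pi\in\Gamma$. Thus $x=y\circ\pi$ and $j=\pi(i)$, and equivariance gives $\phi_i(x)=\phi_j(y)$.

The map $(x,i)\mapsto x_i$ from the compact space $Z\times Q$ is a quotient map onto its closed image. So $g$ is continuous, and it extends to $\Delta^n$ by Tietze's theorem.

For each $x\in Z$, one of the $c$ components of $\phi(x)$ is a nonzero vector $u\in U$. The corresponding coordinate of $\sum_iu_ig(x_i)$ is $\sum_i|u_i|^2>0$. Hence $g$ has no solution in $Z$.

### 4.5 Proof of the claim when a proper nonempty set is tight

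Let $T_i$ be the smallest tight set containing $i$, and put
$$R=\{i:\ |T_i|<\max_j|T_j|\}.$$
If $j\in T_i$, then $T_j\subseteq T_i$. Hence $R=\bigcup_{i\in R}T_i$ is tight. Clearly $R\ne Q$.

We also have $R\ne\emptyset$. Otherwise all the $T_i$ have the same size, so $j\in T_i$ implies $T_j=T_i$. The distinct $T_i$ then partition $Q$, and the tight sets are exactly the unions of parts. A proper nonempty tight set $T$ would have tight complement. This would give $\nu(T)+\nu(Q\setminus T)=m$, contrary to connectedness.

If $x,y\in Z$ and $x_i=y_j$, Lemma 5 shows that $T_i\subseteq I$ and that $\pi(T_i)$ is a tight set containing $j$. Thus $|T_j|\le|T_i|$, and by symmetry the sizes are equal. Consequently the compact sets
$$A_1=\{x_i:x\in Z,\ i\in R\},\qquad A_0=\{x_i:x\in Z,\ i\notin R\}$$
are disjoint. Choose $\psi:\Delta^n\to[0,1]$ equal to $1$ on $A_1$ and to $0$ on $A_0$.

Let $U'\subseteq\mathbb K^R$ be the coordinate projection of $U$, and let $m'=\dim U'$. Connectedness gives
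$$m'=m-\nu(Q\setminus R)\ge\nu(R)+1.$$
Put $c=\lfloor e(\nu(R)+\alpha)/m'\rfloor+1$. By (7), $\beta cm'>\dim Z_R$. Lemma 1 therefore provides $g_0:\Delta^n\to\mathbb K^c$ under which no tuple of $Z_R$ satisfies $U'$.

Set $g=\psi g_0$. For $x\in Z$ and $u\in U$,
$$\sum_{i\in Q}u_ig(x_i)=\sum_{i\in R}u_ig_0(x_i).$$
For each $x$, this is nonzero for some $u$. Finally, since $\alpha\le1/(4m)$,
$$c\le\Big(1-\frac{1-\alpha}{m}\Big)e+1\le(1-2\alpha)e+b.$$

This proves the claim in both cases, and with it Proposition 4 and Theorem A. ∎

## 5. Proof of Corollary B

Let $L=\{y\in\mathbb K^Q:\sum_iu_iy_i=0\text{ for all }u\in U\}$ be the space of scalar arrays obeying the equations. Then $m=q-\dim L$, and $U$ and $L$ have the same symmetries. For $E\le\Gamma(U)$, averaging over $E$ shows that $U^E=0$ exactly when the indicator of every $E$-orbit lies in $L$. This gives two tests.

* **Sufficient.** If $E\le\Gamma(U)$ is elementary abelian and all $E$-invariant arrays lie in $L$, then $N=N_0$ for all $d$, by Section 3. So $U$ is good, by Theorem A(2).
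* **Necessary.** If $U$ is good, then $Q$ is partitioned into the orbits of the groups acting on its components. Each orbit has size $1$ or a prime power, and its indicator lies in $L$.

**Item 1.** Here $\dim L=s(r-1)+1$. A nonempty set whose indicator lies in $L$ has size divisible by $st$, which proves necessity. If $st$ is a prime power, let elementary abelian groups act regularly on $[s]$ and on $[t]$. Arrays invariant under their product depend only on $j$, so they lie in $L$.

**Item 2.** Here $\dim L=1+\sum_j(s_j-1)$. An additive array with two nonconstant summands takes at least three values. So an indicator in $L$ depends on at most one coordinate $i_j$, and its support has size divisible by $q/s_j$. This proves necessity. Conversely, let elementary abelian $p$-groups act regularly on all factors other than $[s_j]$. The invariant arrays depend only on $i_j$.

**Item 3.** Part (i) of Simon's conclusion says that the array on $\mathbb Z_2^a\oplus\mathbb Z_2^h\oplus\mathbb Z_r$ descends to an array $y(z,u)$ on $\mathbb Z_2^h\times\mathbb Z_r$. Part (ii) says that, for all $u\ne v$, the sum $y(z,u)+y(z+\mathbf 1,v)$ is independent of $z$. Taking Fourier coefficients in $z$, this becomes
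$$\hat y(J,u)+(-1)^{|J|}\hat y(J,v)=0\qquad(\emptyset\ne J\subseteq[h],\ u\ne v).$$
The set $J=\emptyset$ contributes $r$ dimensions to $L$. Each odd $J$ contributes one. Each nonempty even $J$ contributes one if $r=2$, and none if $r\ge3$. Hence $\dim L$ is $2^h+1$ or $2^{h-1}+r$ respectively. The translation group $\mathbb Z_2^{a+h}$ passes the sufficient test. So $N=N_0=(d+1)(q-1)-d(\dim L-1)$.

**Item 4.** A nonconstant array $j\mapsto a+b\zeta^j$ takes $q\ge3$ values, so it is not an indicator. If $U$ is good, the necessary test therefore gives a single orbit. Thus $\Gamma(U)$ contains a transitive elementary abelian group.

A symmetry $\pi$ satisfies $\zeta^{\pi(j)}=a+b\zeta^j$ for some $a,b$. Summing over $j$ gives $a=0$, so $\pi$ is a translation. Hence $\Gamma(U)=\mathbb Z/q$, and $q$ must be prime. For prime $q$, this group passes the sufficient test.

**Item 5.** The system is connected, and each symmetry acts on the line $U$ by $\pm1$. It is good exactly when some involution acts by $-1$. This happens exactly when the coefficients can be paired with their negatives. ∎

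## 6. Proof of Theorem C

We use the following result.

**Theorem** ([AKS, Theorem 2.2]). *If $M\ge2$ is not a prime power, every finite complex with a free action of the symmetric group $S_M$ admits an equivariant map to $(\mathbb R^2)^M\setminus\{(v,\dots,v):v\in\mathbb R^2\}$.*

We will consider tuples in which only some pairs are required to be disjoint. Symmetric configurations of this kind were considered by Frick and Soberón [FS] in connection with upper bounds. No result of that paper is used.

### 6.1 Setup

Fix $0<\varepsilon<1$ and put $M_0=\lfloor q/\varepsilon\rfloor+1$. For $D\ge2$, let $n+1=\lfloor(q-\varepsilon)D\rfloor$. Let $K$ be the union of the faces of $\Delta^n$ with at most $(n+1)/q$ vertices. Every disjoint $q$-tuple has an entry in $K$.

Choose $f:\Delta^n\to\mathbb R^D$ generic for the Tverberg systems with at most $M_0$ points. By (1), any $M\le M_0$ distinct points with a common image satisfy
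$$\sum_{i=1}^M\dim x_i\ge(M-1)D.\tag{8}$$

On $\Delta^n$, let $\operatorname{dist}$ be half the $\ell^1$-distance between barycentric coordinates. It is at most $1$, with equality exactly for points with disjoint supports.

Let $\mathcal H$ be the finite set of graphs $H$ on a vertex set $[M]$, with $q\le M\le M_0$, that contain the complete graph on $[q]$. For $H\in\mathcal H$, $\eta>0$ and $\theta\ge0$, let $Z(H,\eta,\theta)$ be the compact set of $x\in K^M$ such that

* $f(x_1)=\dots=f(x_M)$;
* $\operatorname{dist}(x_i,x_j)\ge\eta$ for all $i\ne j$;
* $\operatorname{dist}(x_i,x_j)\ge1-\theta$ for all edges $ij$ of $H$.

A map defined on $K$ *splits* a set of tuples if it is nonconstant on the entries of each tuple.

### 6.2 Splitting with boundedly many coordinates

**Lemma 6.** *For each $H\in\mathcal H$ there is an integer $c(H)$, depending only on $H$, $q$ and $\varepsilon$, with the following property. For every $\eta>0$ there are $\theta>0$ and a map $K\to\mathbb R^{c(H)}$ that splits $Z(H,\eta,\theta)$.*

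*Proof.* We use downward induction on $M$ and, for fixed $M$, downward induction on the number of edges.

*Step 1: two cases in which the set is empty.* If $M=M_0$, then every $x\in K^M$ has
$$\sum_i\dim x_i\le M_0(1-\varepsilon/q)D<(M_0-1)D.$$
So $Z(H,\eta,0)$ is empty by (8).

Next suppose that $H$ is vertex-transitive and $q\nmid M$. We use the standard clique–coclique argument. An independent set $I$ meets every automorphic image of the clique $[q]$ in at most one vertex. Averaging over the automorphisms gives $q|I|\le M$, and hence $|I|\le(M-1)/q$.

If $x\in Z(H,\eta,0)$, the indices whose supports contain a given vertex of $\Delta^n$ form an independent set. Therefore
$$\sum_i(\dim x_i+1)\le(n+1)\frac{M-1}q<(M-1)D,$$
again contradicting (8).

In both cases, compactness shows that $Z(H,\eta,\theta)$ is empty for some $\theta>0$. Take $c(H)=0$.

*Step 2: an equivariant map.* In the remaining cases $M<M_0$, and either $q\mid M$ or $H$ is not vertex-transitive. Let $\Omega\subseteq K^M$ be the compact semialgebraic set of tuples with pairwise distances at least $\eta$. There is an $\operatorname{Aut}(H)$-equivariant map $\phi:\Omega\to(\mathbb R^2)^M$ that misses the diagonal. If $q\mid M$, then $M$ is not a prime power, and the cited theorem applies. If $H$ is not vertex-transitive, take the constant map given by the indicator of one vertex orbit. After rescaling,
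$$\max_{i,j}|\phi_i(x)-\phi_j(x)|\ge2\qquad\text{for all }x\in\Omega.\tag{9}$$

*Step 3: applying the induction hypothesis.* Concatenating maps given by the induction hypothesis, we obtain $\theta_1>0$ and a map $g_1$ that splits $Z(H',\eta,\theta_1)$ for every proper supergraph $H'$ of $H$ on $[M]$. If $H$ is complete, take $\theta_1=1$ and let $g_1$ map to $\mathbb R^0$.

By uniform continuity, choose $0<\eta'\le\min(\eta/2,\theta_1/4)$ such that, for $x,x'\in\Omega$,
$$\max_i\operatorname{dist}(x_i,x'_i)<\eta'\quad\Longrightarrow\quad\max_i|\phi_i(x)-\phi_i(x')|\le\tfrac12.\tag{10}$$

Let $H^+$ be $H$ with an isolated vertex added. By induction, there are $\theta_2>0$ and a map $g_2$ that splits $Z(H^+,\eta',\theta_2)$.

Put $\theta=\min(\theta_1/2,\theta_2)$. Let $Z'$ be the compact set of tuples in $Z(H,\eta,\theta)$ on which both $g_1$ and $g_2$ are constant. It remains to split $Z'$.

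*Step 4: overlapping tuples.* We claim that
$$x,y\in Z',\quad x_a=y_{a'}\quad\Longrightarrow\quad|\phi_a(x)-\phi_{a'}(y)|\le\tfrac12.\tag{11}$$

All entries of $x$ and $y$ have the same image under $(f,g_2)$. Each $y_j$ is at distance less than $\eta'$ from some $x_i$. Otherwise $(x_1,\dots,x_M,y_j)$ would be a tuple in $Z(H^+,\eta',\theta_2)$ on which $g_2$ is constant. Since $2\eta'\le\eta$, there is a permutation $\pi$ with
$$\operatorname{dist}(x_i,y_{\pi(i)})<\eta'\quad\text{for all }i,\qquad\pi(a)=a'.$$

If $\pi(i)\pi(j)$ is an edge of $H$, then $\operatorname{dist}(x_i,x_j)\ge1-\theta-2\eta'\ge1-\theta_1$. Hence $x\in Z(H\cup\pi^{-1}H,\eta,\theta_1)$. Since $g_1$ is constant on $x$, the graph $H\cup\pi^{-1}H$ is not a proper supergraph of $H$. Thus $\pi\in\operatorname{Aut}(H)$. Applying (10) to $x$ and $y\circ\pi$, and using equivariance, proves (11).

*Step 5: two more coordinates.* Consider the compact set
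$$\mathcal R=\{(x_a,\phi_a(x)):x\in Z',\ a\in[M]\}\subseteq K\times\mathbb R^2.$$
By (11), its fibres over $K$ have diameter at most $1/2$. For $z\in K$, choose $v_z$ in the fibre over $z$, or put $v_z=0$ if that fibre is empty. By compactness, $z$ has a neighbourhood $O_z$ such that $|v-v_z|<1$ whenever $(z',v)\in\mathcal R$ and $z'\in O_z$.

Combine the vectors $v_z$ by a partition of unity subordinate to these neighbourhoods. This gives $g_3:K\to\mathbb R^2$ with $|g_3(z)-v|<1$ for all $(z,v)\in\mathcal R$. By (9), $g_3$ splits $Z'$.

Thus $(g_1,g_2,g_3)$ splits $Z(H,\eta,\theta)$. The number of coordinates is
$$c(H)=\sum_{H'}c(H')+c(H^+)+2,$$
which is independent of $D$ and $\eta$. ∎

### 6.3 Conclusion

Apply Lemma 6 to the complete graph on $[q]$, with $\eta=1$. Extend the resulting map to $g:\Delta^n\to\mathbb R^c$, where $c$ depends only on $q$ and $\varepsilon$. Following the constraint method of Gromov and Blagojević–Frick–Ziegler [G, BFZ1], put
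$$F=\big(f,\ g,\ \operatorname{dist}(\cdot,K)\big):\Delta^n\to\mathbb R^{D+c+1}.$$

Suppose that a disjoint $q$-tuple has a common image under $F$. One entry lies in $K$, so the last coordinate forces all entries to lie in $K$. The tuple then belongs to the set split by $g$, a contradiction. Hence, for all $d\ge c+3$,
$$N_q(d)\ge\big\lfloor(q-\varepsilon)(d-c-1)\big\rfloor.$$
Since $\varepsilon$ was arbitrary, $\liminf N_q(d)/d\ge q$.

If $q+1$ is a prime power, the topological Tverberg theorem gives $N_q(d)\le N_{q+1}(d)=q(d+1)$. The limit is then $q$. ∎
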